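\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\EM}{\mathsf{EM}}
\newcommand{\Adv}{\operatorname{Adv}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cK}{\mathcal{K}}

\title[Key-Alternating Ciphers Beyond the Birthday Bound]{Indifferentiability of Key-Alternating Ciphers\\ Beyond the Birthday Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

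\begin{document}

\begin{abstract}
A key-alternating cipher, or iterated Even--Mansour cipher, interleaves key additions with $r$ public random permutations of $\{0,1\}^n$. It is the standard abstraction of block ciphers such as AES. It has been known since 2013 that a constant number of rounds makes this construction indifferentiable from an ideal cipher. However, the known proofs stop far short of the birthday bound of $2^{n/2}$ queries, and their simulators multiply the number of queries polynomially.

We prove that $r$ rounds with a single $n$-bit key are indifferentiable from an ideal cipher up to $2^{(1-O(1/r))n}$ queries, with a simulator that makes no more queries than the distinguisher is allowed. Together with a counting attack, this shows that $\Theta(1/\varepsilon)$ rounds are necessary and sufficient to withstand $2^{(1-\varepsilon)n}$ queries. With $n$ rounds the cipher withstands $2^n/\mathrm{poly}(n)$ queries.

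The simulator tolerates collisions. It embeds each value of the ideal cipher along a conditioned random walk through a third of the rounds, and it uses a quota for each key to decide which partial evaluations to complete.
\end{abstract}

\maketitle

\section{Introduction}

Many security proofs treat a block cipher as an \emph{ideal cipher}: a family $E=(E_k)_{k\in\{0,1\}^n}$ of independent uniformly random permutations of $\{0,1\}^n$. An actual block cipher is assembled from a few fixed public permutations, and a basic question is how much is lost by doing so. We study this question for the key-alternating design. Throughout, $N=2^n$.

\begin{definition}[Iterated Even--Mansour cipher]
A \emph{key schedule} is a sequence $\gamma_0,\dots,\gamma_r$ of permutations of $\{0,1\}^n$. Given permutations $P=(P_1,\dots,P_r)$ of $\{0,1\}^n$, a key $k$ and a plaintext $x$, put
\[
v_0=x,\qquad v_i=P_i\big(v_{i-1}\oplus\gamma_{i-1}(k)\big)\quad(1\le i\le r),\qquad \EM^P_k(x)=v_r\oplus\gamma_r(k).
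\]
\end{definition}

The main example is the trivial schedule $\gamma_i(k)=k$, in which the same key is added in every round. The appropriate way to compare $\EM^P$ with an ideal cipher is indifferentiability, introduced by Maurer, Renner and Holenstein~\cite{MRH04}.

\begin{definition}[Indifferentiability]
A \emph{distinguisher} $D$ makes forward and inverse \emph{cipher queries}, under keys of its choice, and forward and inverse \emph{permutation queries}. It then outputs a bit. In the real world these queries go to $\EM^P$ and $P$, where $P_1,\dots,P_r$ are independent and uniformly random. In the ideal world they go to an ideal cipher $E$ and to a stateful randomized \emph{simulator} $S$. The simulator may query $E$ but does not see the cipher queries of $D$. The advantage is
\[
\Adv(D,S)=\Big|\PP\big[D^{\EM^P,P}=1\big]-\PP\big[D^{E,S^E}=1\big]\Big|.
\]
The running time of $D$ is unrestricted.
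\end{definition}

If one simulator makes the advantage small for every $D$, then security proofs for single-stage games transfer from the ideal cipher to $\EM^P$~\cite{MRH04,RSS11}. The quality of the transfer depends on the advantage and also on the number of queries made by the simulator.

For a secret key the effect of adding rounds is well understood. Even and Mansour~\cite{EM97} treated one round. Bogdanov, Knudsen, Leander, Standaert, Steinberger and Tischhauser~\cite{BKL12} attacked $r$ rounds with about $N^{r/(r+1)}$ queries. Lampe, Patarin and Seurin~\cite{LPS12} showed that the security exponent tends to $1$ when the round keys are independent, and Chen and Steinberger~\cite{CS14} then matched the attack.

Much less is known about indifferentiability, where the attacker chooses the keys. Andreeva, Bogdanov, Dodis, Mennink and Steinberger~\cite{ABDMS13} proved that five rounds suffice if the round key is derived by a random oracle. Against $q$ queries their advantage is $O(q^{10}/N)$ and their simulator makes $O(q^2)$ queries. Lampe and Seurin~\cite{LS13} handled the trivial schedule with twelve rounds, advantage $O(q^{12}/N)$ and $O(q^4)$ simulator queries. Dai, Seurin, Steinberger and Thiruvengadam~\cite{DSST17} showed that five rounds are necessary and sufficient for such schedules, and Guo, Wang and Lin~\cite{GWL23} ruled out general iterated ciphers with three calls. The positive results all have bounds of the form $q^c/N$ with $c$ well above $2$. To our knowledge, it has remained open whether any number of rounds gives indifferentiability up to $N^{1/2}$ queries.

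We show that the security exponent tends to $1$, and that the simulator need not increase the number of queries.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $n,r,q\ge1$ and every key schedule, there is a simulator $S$ such that every distinguisher $D$ making at most $q$ queries has
\[
\Adv(D,S)\le r^{20}n^{12}\cdot\frac{q}{N^{1-C/r}}.
\]
The simulator makes at most $q$ queries to $E$ and performs $O(r^2q^2+rnq)$ operations.
\end{theorem}

An operation is a dictionary access, the sampling of an $n$-bit value, or an evaluation of some $\gamma_i^{\pm1}$. The dependence of the exponent on $r$ is optimal up to the value of $C$.

\begin{proposition}\label{prop:attack}
Let $N\ge8$ and $2\le r\le N/2$. For every key schedule there is a distinguisher that makes at most $15rN^{1-1/(r-1)}$ queries and has advantage at least $1-(e^2/N)^r$ against every simulator, even an unbounded one.
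\end{proposition}

Thus, as $n\to\infty$, the least number of rounds that gives indifferentiability up to $N^{1-\varepsilon}$ queries is $\Theta(1/\varepsilon)$. Taking $r=n$ in Theorem~\ref{thm:main} gives $n-O(\log n)$ bits of security.

\begin{remark}
The theorem is asymptotic in $r$. We have not optimized constants, and the proof gives $C=130000$. It says nothing about the round counts of deployed ciphers, for which the results cited above remain the relevant ones.
\end{remark}

\subsection{Technical Overview}

A simulator keeps partial tables for $P_1,\dots,P_r$. When it sees that the distinguisher is evaluating the cipher at some point, it completes that evaluation in advance, in agreement with $E$. The usual method samples all but one or two of the missing entries, sets the remaining ones as $E$ dictates, and aborts if a required position is occupied. With $q\gg\sqrt N$ queries such collisions are unavoidable.

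We split the rounds into three blocks. To complete an evaluation we sample freely in two blocks, and cross the remaining block by a random walk conditioned on its two endpoints, which we call a \emph{bridge}. A bridge may run along existing entries, so collisions do no harm. The likelihood ratio between the two worlds is then an explicit product. It is close to $1$ provided that each bridged block is \emph{uniform}, meaning that the unconditioned walk through it ends at an almost uniformly distributed point. Two things have to be proved.

\medskip
\noindent\textbf{Stage I: Few completions.}
Every completion adds entries, which may force further completions. For each key and each length, the simulator ignores a fixed quota of partial evaluations. It watches those beyond the quota, and completes one when it has grown by $14$ more rounds or collided with another. A matrix martingale inequality shows that only about $qN^{O(1/r)}$ evaluations are ever watched. Watched evaluations therefore rarely meet, and each of their steps, apart from the first in each direction, uses up an entry placed at a chosen position. A completion typically consumes twelve such entries and supplies at most two to each block. Hence the process is subcritical.

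\medskip
\noindent\textbf{Stage II: Local uniformity.}
The quotas ensure that a walk through a block spends less than half of its time on existing entries. Two such walks must then make a fresh choice in the same round, and can be coupled there. This estimate has to survive while a long list of completions is being processed. We process the list in batches whose members are fixed in advance, and show that a fixed batch meets any other evaluation in few rounds.

\medskip
Both stages need the new entries of a block to be freshly random. This fails for a bridged block, and it also fails in the real world, where cipher queries leak information about $P$. We therefore use three variants $S_1,S_2,S_3$ of the simulator, where $S_j$ never bridges block $j$. Until a block ceases to be uniform, the three variants have nearly the same law. So we may analyze block $j$ under $S_j$.

\subsection{Comparison with previous work}

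\paragraph{\bf Coupling with the real world}
Completing evaluations in advance comes from work on Feistel networks~\cite{HKT11,CHK16}. From Holenstein, K\"unzler and Tessaro~\cite{HKT11} we also take two devices: the distinguisher is made to recompute its cipher queries, and entire executions of the two worlds are matched with each other. The comparison of probabilities is an instance of Patarin's H-coefficient method~\cite{Pat08}. The difference here is that the two probabilities agree to within a factor $1\pm1/N$ per completion, however many collisions occur.

\medskip
\paragraph{\bf Termination}
Earlier simulators bound the number of completions by versions of an argument of Seurin~\cite{Seu09}, which counts tuples of entries in a few detection rounds and loses a polynomial factor. Our bound on watched evaluations plays a role similar to that of the sum-capture estimate in the secret-key analysis of two rounds by Chen, Lampe, Lee, Seurin and Steinberger~\cite{CLLSS14}. We obtain it from Tropp's matrix Freedman inequality~\cite{Tro11}, which is the only non-elementary result that we use.

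\medskip
\paragraph{\bf Local uniformity}
Coupling two evaluations at a round in which both are fresh is the method of~\cite{LPS12}. Studying each location in an auxiliary process that has exact independence there, and then comparing processes, is how Hayes~\cite{Hay13} and Jain, Mizgerd and Vigoda~\cite{JMV26} prove local uniformity for Glauber dynamics on graph colorings. Our variants $S_j$ are a device of the same kind.

\medskip
\paragraph{\bf Other constructions}
Maurer and Tessaro~\cite{MT07} achieved indifferentiability up to $N^{1-\varepsilon}$ queries for a different task, the domain extension of public random functions, using a construction based on expander graphs.

\subsection{Notation}
We write $(N)_a=N(N-1)\cdots(N-a+1)$, and $\|\cdot\|$ is the spectral norm. Theorem~\ref{thm:main} is trivial for $r\le C$, so outside the appendix we assume $r\ge70000$. Set
\[
L=\lfloor r/5000\rfloor\ge14,\qquad \kappa=5n,\qquad H=60n,
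\]
and let $\theta$ be the largest power of $1/2$ such that
\begin{equation}\label{eq:theta}
\theta\le\frac{N^{-2/L}}{100\,rn}.
\end{equation}
The \emph{quotas} are the non-increasing sequence of integers
\[
h(\ell)=\max\{\theta^{\ell+4}N,\,H\}\quad(0\le\ell\le L),\qquad h(\ell)=0\quad(\ell>L).
\]
The letter $Q$ denotes a positive integer bounding the number of permutation queries. In Sections~\ref{sec:construction}--\ref{sec:uniformity} we assume that
\begin{equation}\label{eq:M}
M:=2rQ\le\theta^{12}N.
\end{equation}
In particular $N\ge\theta^{-12}$. Distinguishers are deterministic, without loss of generality.

\subsection{Outline of Paper}
Section~\ref{sec:construction} defines the simulator. Section~\ref{sec:validity} compares its variants with each other and with the real world. Section~\ref{sec:analysis} bounds the number of completions, and Section~\ref{sec:uniformity} shows that the blocks stay uniform. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof}, and Proposition~\ref{prop:attack} is proved in Appendix~\ref{app:attack}.

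\section{Construction of the Simulator}\label{sec:construction}

\subsection{The graph of partial evaluations}

The simulator maintains tables $T=(T_1,\dots,T_r)$, initially empty. Each $T_i$ is a partial permutation, viewed as a set of \emph{entries} $(u,v)$ with input $u$ and output $v$.

A \emph{node} at level $i\in\{0,\dots,r\}$ is a triple $(i,v,u)$ with $u,v\in\{0,1\}^n$, and its \emph{key} is $\gamma_i^{-1}(u\oplus v)$. It records the values before and after a key addition. For every entry $(u,v)\in T_i$ and every key $k$, the directed graph $\Gamma(T)$ has the arc
\[
\big(i-1,\;u\oplus\gamma_{i-1}(k),\;u\big)\longrightarrow\big(i,\;v,\;v\oplus\gamma_i(k)\big).
\]
So $\Gamma(T)$ is a disjoint union of paths, and the key is constant along each path. For each key, exactly $N-|T_i|$ nodes at level $i$ have no incoming arc, and the same number at level $i-1$ have no outgoing arc. A path with key $k$ from $(0,x,\cdot)$ to $(r,\cdot,y)$ \emph{agrees with} $E$ if $E_k(x)=y$.

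\begin{definition}[Walks]
At a node of level $i-1$, the \emph{forward walk} follows the outgoing arc if there is one. Otherwise it \emph{jumps} to a uniformly random node of level $i$ that has the same key and no incoming arc. The \emph{backward walk} is defined symmetrically.
\end{definition}

A jump specifies a new entry that can be added to $T_i$. The walk has the law of the path through its starting node in $\Gamma(\Pi)$, where $\Pi$ is a uniformly random extension of $T$ to permutations. In either direction, the probability of a given trajectory is the product of $1/(N-|T_i|)$ over the rounds $i$ in which it jumps.

Partition the rounds into three consecutive \emph{blocks}, each of length at least $\lfloor r/3\rfloor\ge1666L$. A block with rounds $a+1,\dots,b$ has its \emph{left boundary} at level $a$ and its \emph{right boundary} at level $b$. Its \emph{segments} are the components of $\Gamma(T)$ restricted to levels $a,\dots,b$. The length of a segment is its number of arcs, and may be $0$. For nodes $\alpha,\beta$ on the left and right boundaries of block $j$, let $p_j(\alpha,\beta)$ be the probability that the forward walk from $\alpha$ reaches $\beta$.

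\subsection{Labeling the segments}

Entries are inserted one at a time, and each insertion is declared \emph{forward} or \emph{backward}. A \emph{slot} is a possible input, or a possible output, of a specified round. It is \emph{filled} if some entry of that round has this input or output. A forward insertion of $(u,v)$ has the input $u$ as its slot and $v$ as its \emph{value}. A backward insertion has the output $v$ as its slot and $u$ as its value.

For each key, an insertion joins two segments of its block into a new one. The old segment on the side of the slot is the \emph{parent}, and the one on the side of the value is the \emph{target}. For this key, the insertion is an \emph{extension} if the target has length $0$, and a \emph{merge} otherwise. A segment serves as a parent or target at most once.

\begin{definition}[Labels]\label{def:labels}
Segments of length $0$ are \emph{free}. Every other segment is labeled when it is created.
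\begin{enumerate}
\item If its parent and target are both free, it is a \emph{candidate}. The first $h(\ell)$ candidates with a given block, key and length $\ell$ are \emph{free}. All later ones are \emph{watched}, with age $0$.
\item If it is created by an extension whose parent is watched with age $a\le12$, it is \emph{watched}, with age $a+1$.
\item In all other cases it is \emph{ripe}.
\end{enumerate}
\end{definition}

\begin{fact}\label{fact:length}
A segment of length $\ell$ that is not ripe contains a past or present free segment of length at least $(\ell-14)/2$. Hence $\ell\le2L+14$, and every segment that spans a block is ripe.
\end{fact}

\begin{proof}
A watched segment consists of two free segments and at most $14$ further arcs. Free segments have length at most $L$.
\end{proof}

\subsection{Completing one segment}

A completion will produce a path from level $0$ to level $r$ that agrees with $E$. The nodes of the completed paths are called \emph{finished}. A segment is either entirely finished or entirely unfinished. If $m_k$ paths with key $k$ have been completed so far, each level has $N-m_k$ unfinished nodes with key $k$.

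Arrange the three blocks in a circle by identifying the key-$k$ nodes $(0,x,\cdot)$ and $(r,\cdot,E_k(x))$. Crossing this junction takes one query to $E$. It matches unfinished nodes with unfinished nodes, because completed paths agree with $E$. On the circle, any two blocks are adjacent.

\begin{definition}[Completion]\label{def:completion}
Let $\sigma$ be an unfinished past or present segment, and call its block the \emph{home block}. Let $b$ be one of the other two blocks. To \emph{complete $\sigma$ with a bridge in $b$}, do the following.
\begin{enumerate}
\item Walk forward from $\sigma$ to the right boundary of the home block, and then backward from $\sigma$ to its left boundary.
\item Walk through the block that is neither the home block nor $b$, starting at the node reached on the boundary that it shares with the home block.
\item Nodes $\alpha$ and $\beta$ on the two boundaries of $b$ are now determined. Sample the forward walk from $\alpha$ conditioned on reaching $\beta$. (If $p_b(\alpha,\beta)=0$, the simulator gives up and answers $0^n$ from then on.)
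\end{enumerate}
Insert the entries specified by the jumps. In the home block, use the order and the directions of step (1). In the block following it on the circle, insert forward from left to right. In the block preceding it, insert backward from right to left.
\end{definition}

A completion makes exactly one query to $E$. The order and directions of the insertions in each block do not depend on $b$. Outside $b$, they are the order and directions in which the entries were sampled.

\subsection{The global simulator}

\begin{definition}[The simulators $S_1,S_2,S_3$]
A \emph{stage} for a block begins by listing, in a fixed order, the unfinished ripe segments of that block. It then goes through the list and completes each member that is still unfinished. A \emph{cycle} consists of one stage for each of the blocks $1,2,3$, in this order.

On a permutation query whose slot is filled, $S_j$ answers from its tables. Otherwise it makes an insertion at that slot with a uniformly random admissible value. It then runs a cycle, repeats this until no unfinished ripe segment remains at the end of a cycle, and returns the value. In each completion, $S_j$ puts the bridge in the lowest-numbered block that is neither the home block nor block $j$.
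\end{definition}

\begin{definition}[Uniform block]
Block $j$ is \emph{uniform} if, for every key $k$ and all unfinished key-$k$ nodes $\alpha,\beta$ on its left and right boundaries,
\begin{equation}\label{eq:uniform}
\big|(N-m_k)\,p_j(\alpha,\beta)-1\big|\le1/N.
\end{equation}
\end{definition}

Fix a distinguisher that makes at most $Q$ permutation queries. For the analysis only, we add a \emph{monitor} to the ideal world. Just before each completion, the monitor stops the execution if $Q$ completions have already been made, or if one of the two blocks other than the home block is not uniform. In a monitored execution the simulator never gives up, and the tables hold at most $Q+rQ\le M$ entries in total. Let $\PP_j$ denote the law of the monitored execution with $S_j$. Our main technical result is the following.

\begin{theorem}\label{thm:monitor}
Under \eqref{eq:M}, we have $\PP_1[\text{the monitor stops the execution}]\le\theta^{-10}M/N$.
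\end{theorem}

\section{Validity of the Simulation}\label{sec:validity}

\subsection{Comparing the three variants}

The \emph{trace} of a monitored execution lists, in order, the queries of $D$ with their answers and the completed paths. The answer to a permutation query is recorded as soon as it is chosen. The tables, the labels, the lists and the decisions of the monitor are functions of the trace so far, and these functions do not depend on $j$.

Let $\tau$ be a possible trace, with final tables $T$. Let $\mathcal A_\tau$ be the event that $E$ agrees with all cipher answers and completed paths in $\tau$. Each new entry of round $i$ is chosen with a factor $1/(N-|T_i|)$, for the size of $T_i$ at that time. Conditioning a bridge divides by $p_b(\alpha,\beta)$. Hence
\begin{equation}\label{eq:trace}
\PP_j[\tau]=\PP[\mathcal A_\tau]\cdot\prod_{i=1}^r\frac1{(N)_{|T_i|}}\cdot\prod_{\text{completions}}\frac1{p_b(\alpha,\beta)},
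\end{equation}
where each $p_b(\alpha,\beta)$ is evaluated just before its completion. Only the choice of $b$ depends on $j$.

\begin{lemma}\label{lem:variants}
For every set $\mathcal T$ of traces and every $j$, we have $\PP_1[\mathcal T]\le\PP_j[\mathcal T]+2Q/N$.
\end{lemma}

\begin{proof}
A trace has at most $Q$ completions, and before each of them both possible choices of $b$ are uniform. By \eqref{eq:uniform} and \eqref{eq:trace},
\[
\PP_j[\tau]\ge\Big(\frac{1-1/N}{1+1/N}\Big)^Q\PP_1[\tau]\ge(1-2Q/N)\,\PP_1[\tau].
\]
Now sum over $\tau\in\mathcal T$.
\end{proof}

\subsection{Coupling with the real world}

Call $D$ \emph{thorough} if it ends by recomputing each of its cipher queries, from the key and plaintext, with $r$ forward permutation queries.

\begin{proposition}\label{prop:valid}
If $D$ is thorough and makes at most $Q$ permutation queries, then
\[
\Adv(D,S_1)\le\PP_1[\text{the monitor stops the execution}]+Q/N.
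\]
\end{proposition}

\begin{proof}
Let $\tau$ be a trace of positive probability that is not stopped, with final tables $T$. As $D$ is thorough, each of its cipher queries is the start of a path of length $r$ in $\Gamma(T)$. The segments of this path are ripe by Fact~\ref{fact:length}, so the path has been completed. Therefore $\mathcal A_\tau$ says only that $E$ agrees with the completed paths, and
\[
\PP[\mathcal A_\tau]=\prod_{\text{completions}}\frac1{N-m_k},
\]
where $k$ is the key of the completion and $m_k$ is evaluated just before it. The middle factor of \eqref{eq:trace} is the probability that the real permutations $P$ extend $T$. So \eqref{eq:uniform} gives
\begin{equation}\label{eq:ratio}
\PP[P\text{ extends }T]\ge(1-1/N)^Q\,\PP_1[\tau].
\end{equation}

Suppose that $P$ extends $T$. Then each permutation answer in $\tau$ is the answer of $P$. Each completed path is the path of $\Gamma(P)$ through the segment being completed. Each cipher answer lies on a completed path, so it is the answer of $\EM^P$. By induction along the trace, $P$ determines $\tau$, and $D$ has the same view in the real world as in $\tau$. In particular the events in \eqref{eq:ratio} are disjoint for different $\tau$.

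Sum \eqref{eq:ratio} over the unstopped traces with a given output. The real probability of that output is at least its ideal probability, minus the probability of stopping, minus $Q/N$. This holds for both outputs, which proves the claim.
\end{proof}

\section{Analysis of the Number of Completions}\label{sec:analysis}

The goal of this section is the following bound. Put $W=60\,\theta^{-4}M$.

\begin{proposition}\label{prop:count}
For each $j$,
\[
\PP_j[\text{at least $Q/3$ completions have home block $j$}]\le\frac1N+\frac{120W^2}{NQ}.
\]
\end{proposition}

We fix $j$ and work under $\PP_j$. In this section all insertions, slots and segments belong to block $j$, and all counts refer to the whole monitored execution. There are at most $M$ insertions. Since $S_j$ never bridges block $j$, the value of each insertion is uniform on at least $N/2$ strings, given $E$ and everything that precedes it.

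Let $t$ be an insertion in round $i$ with value $z$, and let $k$ be a key. If $t$ is forward, its \emph{pointer} $\ptr(t,k)$ is the input $z\oplus\gamma_i(k)$ of round $i+1$. If $t$ is backward, it is the output $z\oplus\gamma_{i-1}(k)$ of round $i-1$. The pointer is undefined if that round is outside the block. The following properties are immediate.
\begin{itemize}
\item[(P1)] For fixed $t$, the map $k\mapsto\ptr(t,k)$ is injective. For fixed $k$, the pointer equals any given slot with conditional probability at most $2/N$. In particular any given segment of positive length is a target with conditional probability at most $2/N$.
\item[(P2)] The insertion $t$ is a merge for $k$ exactly when $\ptr(t,k)$ is already filled. So it is a merge for at most $M$ keys.
\item[(P3)] Suppose that $t$ is an extension for $k$ and that the new segment goes on to grow by extensions. The next of these in the same direction as $t$ has slot $\ptr(t,k)$.
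\end{itemize}

\subsection{Concentration estimates}

Let $\xi_1,\xi_2,\dots$ be a finite adapted sequence with values in $[0,1]$ and conditional means $\mu_1,\mu_2,\dots$. Since $e^\xi\le1+2\xi$ on $[0,1]$, the process $\exp(\sum\xi_t-2\sum\mu_t)$ is a supermartingale. Hence
\begin{equation}\label{eq:chernoff}
\PP\Big[\sum\xi_t\ge2\sum\mu_t+\kappa\Big]\le e^{-\kappa}.
\end{equation}
We also need the matrix Freedman inequality.

\begin{theorem}[{\cite[Corollary 1.3]{Tro11}}]\label{thm:freedman}
Let $\Delta_1,\Delta_2,\dots$ be a finite martingale difference sequence of real $d_1\times d_2$ matrices with $\|\Delta_t\|\le\rho$. Suppose that $\sum_t\EE_{t-1}[\Delta_t\Delta_t^{\mathsf T}]$ and $\sum_t\EE_{t-1}[\Delta_t^{\mathsf T}\Delta_t]$ both have norm at most $\nu$ almost surely. Then for all $x\ge0$,
\[
\PP\Big[\Big\|\sum_t\Delta_t\Big\|\ge x\Big]\le(d_1+d_2)\exp\Big(-\frac{x^2/2}{\nu+\rho x/3}\Big).
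\]
\end{theorem}

For $\ell\ge1$, let $C_{k,\ell}$ be the number of candidates with key $k$ and length $\ell$. Among these, let $X_{k,\ell}$ count the free ones and let $Y_{k,\ell}$ count those created by merges. Let $X_{k,0}$ be the total number of insertions. Then $X_{k,a}\le h(a)$ for all $a\ge0$, and at most $X_{k,a}$ insertions have a key-$k$ parent that is free of length $a$.

For a slot $s$, let $A_a(k,s)$ be the number of insertions $t$ whose key-$k$ parent is free of length $a$ and which have $\ptr(t,k)=s$. Let $F$ be the set of slots that are filled at the end, so that $|F|\le2M$, and put
\[
R_{k,a}=\sum_{s\in F}A_a(k,s).
\]
We omit the subscript $k$ to denote the sum over all keys.

\begin{lemma}\label{lem:conc}
With probability at least $1-1/N$, the following hold for all keys $k$, all sets $\cK$ of keys, all $\ell\ge1$ and all $a\ge0$:
\begin{align}
Y_{k,\ell}&\le\frac4N\sum_{b+c=\ell-1}X_{k,b}X_{k,c}+\kappa,\label{eq:c1}\\
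Y_\ell&\le\frac4N\sum_{b+c=\ell-1}\sum_kX_{k,b}X_{k,c}+\kappa M,\label{eq:c2}\\
R_a&\le\frac{8M}NX_a+2\kappa M,\label{eq:c3}\\
\sum_{k\in\cK}R_{k,a}&\le\frac{4M}Nh(a)|\cK|+3\sqrt{2\kappa Mh(a)|\cK|}.\label{eq:c4}
\end{align}
\end{lemma}

\begin{proof}
The left sides vanish if $\ell>r$ or $a>L$. Consider an insertion whose key-$k$ parent is free of length $b$. By (P1), the conditional probability that its target is free of length $c\ge1$ is at most $2/N$ times the current number of such segments, and this number is at most $X_{k,c}$. So \eqref{eq:chernoff} gives \eqref{eq:c1}. By (P2), one insertion increases $Y_\ell$ by at most $M$. Applying \eqref{eq:chernoff} to $Y_\ell/M$ gives \eqref{eq:c2}.

Fix a slot $s$. By (P1), one insertion increases $\sum_kA_a(k,s)$ by at most $1$, and the conditional means of the increments add up to at most $2X_a/N$. So \eqref{eq:chernoff} bounds this sum by $4X_a/N+\kappa$. Taking this for all slots and summing over $F$ gives \eqref{eq:c3}.

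For \eqref{eq:c4}, view $A_a$ as a matrix with $N$ rows and at most $2rN$ columns. Let $B_t$ be its increment at insertion $t$, and put $\Delta_t=B_t-\EE_{t-1}B_t$. By (P1), $B_t$ is a $0/1$ matrix with at most one $1$ in each row and column, so $\|\Delta_t\|\le2$. The set $\cK_t$ of its nonzero rows is determined before the value is drawn, and each key lies in at most $h(a)$ of the sets $\cK_t$. The matrices $B_tB_t^{\mathsf T}$ and $B_t^{\mathsf T}B_t$ are diagonal, and
\[
\sum_t\EE_{t-1}[B_tB_t^{\mathsf T}]\preceq h(a)I,\qquad
\sum_t\EE_{t-1}[B_t^{\mathsf T}B_t]\preceq\frac2N\sum_t|\cK_t|\,I\preceq2h(a)I.
\]
Replacing $B_t$ by $\Delta_t$ only decreases these sums in the semidefinite order. Apply Theorem~\ref{thm:freedman} with $\rho=2$, $\nu=2h(a)$ and $x=3\sqrt{\kappa h(a)}$. As $h(a)\ge\kappa$, we get $\|\sum_t\Delta_t\|\le x$ except with probability $3rNe^{-\kappa}$. Every entry of $\sum_t\EE_{t-1}B_t$ is at most $2h(a)/N$. Therefore, simultaneously for all $\cK$ and $F$,
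\[
\mathbf 1_{\cK}^{\mathsf T}A_a\mathbf 1_F\le\frac{2h(a)}N|\cK||F|+x\sqrt{|\cK||F|},
\]
which gives \eqref{eq:c4}. The total failure probability is at most $7r^2Ne^{-5n}\le1/N$.
\end{proof}

\subsection{Few segments are watched}

\begin{lemma}\label{lem:watched}
If the conclusions of Lemma~\ref{lem:conc} hold, then at most $4\theta^{-4}M$ candidates are watched.
\end{lemma}

\begin{proof}
\textbf{Step 1: a recursion.} We claim that for $\ell\ge3$,
\begin{equation}\label{eq:rec}
C_{k,\ell}\le Y_{k,\ell}+Y_{k,\ell-1}+Y_{k,\ell-2}+R_{k,\ell-2}+R_{k,\ell-3}.
\end{equation}
Let $\sigma_0$ be a candidate with key $k$ and length $\ell$. If it was created by an extension, let $\sigma_1$ be its parent. If $\sigma_1$ was also created by an extension, let $\sigma_2$ be its parent. When defined, $\sigma_d$ is a candidate of length $\ell-d$, and it determines $\sigma_0$. If some $\sigma_d$ was created by a merge, it is counted by $Y_{k,\ell-d}$. Otherwise we have three extensions, and two of them have the same direction. The earlier of the two created $\sigma_d$ for some $d\in\{1,2\}$. Its parent is free of length $\ell-d-1$, and its pointer lies in $F$ by (P3). So it is counted by $R_{k,\ell-d-1}$. This proves \eqref{eq:rec}.

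\smallskip
\textbf{Step 2: lengths at most $L$.} For $\ell\le2$ we have $C_{k,\ell}\le M\le h(\ell)$, so no candidate is watched. Let $3\le\ell\le L$. If $\ell-3\le b+c\le\ell-1$, then
\[
h(b)h(c)/N\le\theta h(\ell).
\]
Indeed, the left side is at most $\theta^4H$ if one of the two factors equals $H$, and otherwise it equals $\theta^{b+c+8}N$. By \eqref{eq:c1}, the three $Y$-terms in \eqref{eq:rec} add up to at most $12r\theta h(\ell)+3\kappa\le h(\ell)/2$.

Let $\cK=\{k:C_{k,\ell}>h(\ell)\}$. For $a\in\{\ell-2,\ell-3\}$ we have $h(a)\le\theta^{-3}h(\ell)$. Using \eqref{eq:c4}, \eqref{eq:M} and $3\sqrt{xy}\le x/8+18y$, we obtain
\[
\sum_{k\in\cK}R_{k,a}\le\tfrac14h(\ell)|\cK|+36\,\theta^{-3}\kappa M.
\]
Summing \eqref{eq:rec} over $\cK$, the number of watched candidates of length $\ell$ is
\[
\sum_{k\in\cK}\big(C_{k,\ell}-h(\ell)\big)\le72\,\theta^{-3}\kappa M=360\,n\theta^{-3}M.
\]

\smallskip
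\textbf{Step 3: lengths greater than $L$.} Put $G_\ell=\theta^\ell N^2+\theta^{-3}M$. We show by induction that $C_\ell\le G_\ell$ for $1\le\ell\le r$. Each of $X_0,C_1,C_2$ is at most $NM\le G_2$. Let $\ell\ge3$, and assume that $X_c\le G_c$ for all $c<\ell$.

Suppose that $b\le c$ and $\ell-3\le b+c\le\ell-1$. Either $h(b)=\theta^{b+4}N$, or $h(c)\le h(b)\le H$. In both cases
\[
\frac4N\sum_kX_{k,b}X_{k,c}\le4\theta^{b+4}G_c+4H^2\le4\theta G_\ell+4H^2.
\]
For $a\in\{\ell-2,\ell-3\}$, \eqref{eq:c3} gives $R_a\le8\theta G_\ell+2\kappa M$. Summing \eqref{eq:rec} over all keys and using \eqref{eq:c2} and \eqref{eq:theta},
\[
C_\ell\le(12r+16)\theta G_\ell+12rH^2+7\kappa M\le G_\ell.
\]
This completes the induction. For $\ell>L$ we have $\theta^\ell N^2\le1$, so $C_\ell\le2\theta^{-3}M$.

Adding up over the at most $r$ lengths, the number of watched candidates is at most $360\,rn\theta^{-3}M\le4\theta^{-4}M$.
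\end{proof}

\subsection{Charging the completions}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Call a pair $(t,k)$ \emph{tracked} if the key-$k$ parent of insertion $t$ is watched, or if $t$ is part of a completion with key $k$. This is determined before the value of $t$ is drawn. We consider three kinds of \emph{accident}:
\begin{enumerate}
\item a tracked pair $(t,k)$ such that $t$ is a merge for $k$;
\item a watched segment that is the target of an insertion;
\item two distinct tracked pairs with the same (defined) pointer.
\end{enumerate}
Let $J_1,J_2,J_3$ be their numbers, and let $J=J_1+J_2+J_3$.

\smallskip
\textbf{Step 1: accidents are rare.} Each watched candidate gives rise to at most $14$ watched segments, one of each age. By Lemmas~\ref{lem:conc} and~\ref{lem:watched}, with probability at least $1-1/N$ there are at most $W$ watched segments and at most $W$ tracked pairs. Let $J'$ count the accidents among the first $W$ watched segments and the first $W$ tracked pairs, ordered by time and then by key. By (P1) and (P2),
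\[
\EE J'\le\frac{2WM}N+\frac{2WM}N+\binom W2\frac2N\le\frac{5W^2}N.
\]
By Markov's inequality, $\PP_j[J\ge Q/24]\le1/N+120W^2/(NQ)$. It remains to show that at most $Q/4+2J$ completions have home block $j$.

\smallskip
\textbf{Step 2: seeds.} Each such completion starts from a ripe segment. Going back through parents and targets, we find inside it a ripe segment whose parent and target are not ripe. Choose one and call it the \emph{seed} of the completion. Different seeds lie on different completed paths, so they are disjoint.

By Definition~\ref{def:labels}, all but at most $J_1+J_2$ of the seeds arise from a watched candidate by $14$ successive extensions. Let $z$ be the number of seeds of this last type, and consider one of them, with key $k$. For at least $12$ of its $14$ extensions $t$, there is an earlier one in the same direction. Let $t'$ be the latest such. Then $(t',k)$ is tracked, and $t$ has slot $\ptr(t',k)$ by (P3). We say that $t$ \emph{uses} $(t',k)$.

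At least $12z$ distinct tracked pairs are used in this way. At least $12z-2J_3$ of them have a pointer that no other tracked pair has. These are used by distinct insertions, since their pointers are distinct.

\smallskip
\textbf{Step 3: counting these insertions.} Let $t$ use such a pair $(t',k)$. At most $Q$ insertions come directly from queries. At most $2Q$ insertions are the first insertion of a walk, since a completion makes at most two walks in block $j$. In the remaining case, $t$ follows an insertion $t^-$ of the same walk, in a completion with some key $k^*$.

We claim that $t^-$ is a merge for $k^*$. If it is not, then $t$ has slot $\ptr(t^-,k^*)$. The pair $(t^-,k^*)$ is tracked, so it equals $(t',k)$, and $k^*=k$. The key-$k$ arc created by $t$ then lies on the path being completed at time $t$. But this arc belongs to a seed, and a seed exists and is unfinished when its own completion begins. That completion begins after the one containing $t$ has ended, so we have a contradiction. Thus the remaining case occurs at most $J_1$ times.

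We conclude that $12z\le3Q+J_1+2J_3$. The number of seeds is at most $J_1+J_2+z\le Q/4+2J$.
\end{proof}

\section{Local Uniformity of the Blocks}\label{sec:uniformity}

In this section we bound the other reason for which the monitor may stop.

\begin{proposition}\label{prop:uniform}
Under $\PP_j$, the probability that block $j$ is not uniform just before some completion with a different home block is at most $4/N$.
\end{proposition}

Fix $j$, and let $w\ge1666L$ be the length of block $j$. Given permutations $\Pi$ for the rounds of this block, a \emph{track} is one of the $N^2$ paths that cross the block in $\Gamma(\Pi)$. If $\Pi$ extends $T$ on the block, let $\cov_T(\pi)$ be the number of arcs of the track $\pi$ that belong to $\Gamma(T)$.

In the next three lemmas we fix a state of a monitored execution, not in the middle of a completion, with tables $T$. We let $\Pi$ be a uniformly random extension of $T$ on block $j$.

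\subsection{Small coverage implies uniformity}

\begin{lemma}\label{lem:couple}
Let $\psi$ be the probability that some unfinished track $\pi$ has $\cov_T(\pi)\ge w/2$. If $\psi\le1/(2N^2)$, then block $j$ is uniform.
\end{lemma}

\begin{proof}
Fix a key $k$. One step of the forward walk preserves the uniform distribution on unfinished key-$k$ nodes. Indeed, the nodes with an outgoing arc are mapped bijectively to those with an incoming arc, and the others are spread evenly over the rest.

Run one walk from an unfinished key-$k$ node $\alpha$ of the left boundary, and another from a uniformly random such node. Let them move independently until the first round in which both have to jump, and together from then on. Two walks that each follow fewer than $w/2$ arcs of $\Gamma(T)$ have a common jumping round. So the walks fail to meet with probability at most $2\psi$. Hence $|p_j(\alpha,\beta)-1/(N-m_k)|\le2\psi$ for every unfinished key-$k$ node $\beta$ of the right boundary, which gives \eqref{eq:uniform}.
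\end{proof}

\subsection{Tracks without ripe segments}

\begin{lemma}\label{lem:base}
With probability at least $1-N^{-4}$, every track $\pi$ that contains no ripe segment of $\Gamma(T)$ has $\cov_T(\pi)\le28L$.
\end{lemma}

\begin{proof}
Fix the left end of $\pi$, with key $k$. Let $U_\ell$ be the current number of key-$k$ segments of length $\ell\ge1$ that are not ripe. These segments are disjoint, so $U_\ell\le M$. By Fact~\ref{fact:length}, $U_\ell=0$ for $\ell>2L+14$, and for $\ell>24$,
\[
U_\ell\le\sum_{a\ge(\ell-14)/2}h(a)\le r\max\{\theta^{\ell/2-3}N,\,H\}.
\]
Put $\lambda=N^{1/(4L)}$. Then $\lambda\le\theta^{-1/8}$ and $\lambda^{2L+14}\le N^{3/4}$. For $\ell\le24$ we get $U_\ell\lambda^\ell/N\le\theta^9$. For $\ell>24$ we get $U_\ell\lambda^\ell/N\le r\max\{\theta^6,HN^{-1/4}\}\le\theta^2$, using $N^{-1/4}\le\theta^3$ and $rH\le\theta^{-1}$.

The track is a forward walk, and $\cov_T(\pi)$ is the total length of the segments that it visits. After its initial segment it makes at most $r$ jumps. Each jump lands on any given segment with conditional probability at most $2/N$. Therefore
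\[
\EE\Big[\lambda^{\cov_T(\pi)}\,\mathbf 1\{\pi\text{ contains no ripe segment}\}\Big]\le N^{3/4}(1+2r\theta^2)^r\le N.
\]
Since $\lambda^{28L}=N^7$, the lemma follows from Markov's inequality and a union bound over the $N^2$ left ends.
\end{proof}

\subsection{The effect of one batch}

\begin{lemma}\label{lem:batch}
Fix a set $\Sigma$ of at most $M$ nodes of block $j$. For a track $\pi$, let $\cov^+(\pi)$ be the number of rounds in which the entry used by $\pi$ belongs to $T$ or is also used by a track $\pi'\ne\pi$ that meets $\Sigma$. With probability at least $1-N^{-4}$, every track satisfies
\[
\cov^+(\pi)\le3\cov_T(\pi)+2L.
\]
\end{lemma}

\begin{proof}
Each node of $\Sigma$ cuts its track into a \emph{left arm} and a \emph{right arm}. Say that $\pi$ has a \emph{right hit} in round $i$ if it uses the same entry there as a right arm with a different key. Define left hits in the same way. Distinct tracks that share an entry have different keys. So $\cov^+(\pi)$ is at most $\cov_T(\pi)$ plus the numbers of right and left hits.

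Fix the left end of $\pi$, and reveal $\Pi$ round by round from left to right. In round $i$, let $u$ be the input of $\pi$. First reveal $\Pi_i$ at all inputs other than $u$ that are used by right arms, and then reveal $\Pi_i(u)$. An arm that uses $u$ and has a different key from $\pi$ cannot cause a hit in round $i+1$, because $\gamma_i$ is injective. For every right arm present in round $i+1$ that does not use $u$ in round $i$, the input to round $i+1$ is known before $\Pi_i(u)$ is revealed. If $u$ is not an input of $T_i$, then $\Pi_i(u)$ is uniform on at least $N-2M$ values. In that case a right hit in round $i+1$ has conditional probability at most $2M/N$.

The probability of $L$ or more hits of this kind is at most $(2rM/N)^L\le\theta^{11L}\le N^{-22}$. Any other right hit is in the first round of the block or directly follows an arc of $\Gamma(T)$. So, except with probability $N^{-20}$, every track $\pi$ has at most $\cov_T(\pi)+L$ right hits. For left hits, fix the right end of $\pi$ and reveal from right to left.
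\end{proof}

\subsection{Uniformity during the execution}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
The simulator $S_j$ fills block $j$ only by drawing uniformly random admissible values. We may therefore suppose that it reads them from independent uniformly random permutations $\Pi$, chosen at the start independently of $E$ and of its other coins. Given the trace so far, $\Pi$ is a uniformly random extension of the current tables.

\smallskip
\textbf{Step 1: each stage is a fixed batch.} At the start of each stage we define a set $\Sigma$ of at most $M$ nodes, independent of $\Pi$ given the trace so far. It will have the property that every path completed in the stage crosses block $j$ along a track that meets $\Sigma$.

One completion finishes at most $r$ members of the list, so only the first $rQ\le M$ members can be completed. If the stage is for block $j$, let $\Sigma$ contain one node from each of these members. Suppose that it is for a block $j'\ne j$. No bridge is placed in $j'$ during this stage. We may therefore draw a uniformly random extension of the tables of $j'$ at the start of the stage, and use it for all walks in $j'$ during the stage. Together with $E$, this extension determines for each member the node at which its completion would enter block $j$. Let $\Sigma$ be the set of these nodes for the first $rQ$ members.

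Let $\mathcal B$ be the event that, for some stage, the conclusion of Lemma~\ref{lem:base} or Lemma~\ref{lem:batch} fails for the state at the start of the stage and its set $\Sigma$. Every cycle directly follows a query or calls for a completion, so there are at most $3(2Q+1)\le N$ stages. Hence $\PP_j[\mathcal B]\le2N^{-3}$.

\smallskip
\textbf{Step 2: coverage stays small.} Suppose that $\mathcal B$ does not occur. Consider a time just before a completion whose home block is not $j$, and a track $\pi$ that is unfinished at this time. The first cycle has no completions, so there has been an earlier stage for block $j$. Take the most recent one. At its start $\pi$ contained no ripe segment, for otherwise $\pi$ would have been finished by its end. So $\pi$ then had coverage at most $28L$.

Since that moment there have been at most three stages, including the current one, and at most one insertion coming directly from a query. All tracks completed in this period differ from $\pi$. By Lemma~\ref{lem:batch}, each stage at most triples $\cov_T(\pi)+L$. The present coverage of $\pi$ is thus at most
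\[
27(29L+1)\le810L<w/2.
\]

\smallskip
\textbf{Step 3: conclusion.} By Step 2, at each such time the quantity $\psi$ of Lemma~\ref{lem:couple} is at most the conditional probability of $\mathcal B$ given the trace so far. These conditional probabilities form a martingale. By Doob's maximal inequality, they ever exceed $1/(2N^2)$ with probability at most $2N^2\,\PP_j[\mathcal B]\le4/N$.
\end{proof}

\section{Indifferentiability: Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:monitor}]
If the monitor stops the execution, then for some $j$ the event of Proposition~\ref{prop:count} or the event of Proposition~\ref{prop:uniform} occurs. Both events are determined by the trace. By Lemma~\ref{lem:variants}, the probability of stopping under $\PP_1$ is at most
\[
3\Big(\frac5N+\frac{120W^2}{NQ}+\frac{2Q}N\Big)\le2.6\cdot10^6\,r\theta^{-8}\frac MN\le\theta^{-10}\frac MN,
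\]
where we used $M=2rQ$ and $\theta^{-1}\ge100r\ge7\cdot10^6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta=2r^2q\,\theta^{-12}/N$. We have $\theta^{-1}\le200\,rnN^{2/L}$. Since $r\ge70000$, we also have $2\cdot200^{12}\le r^6$ and $24/L\le130000/r$. Hence
\[
\eta\le r^{20}n^{12}\,q\,N^{130000/r-1},
\]
and it suffices to achieve advantage at most $\eta$. We may assume that $\eta\le1$. Then \eqref{eq:M} holds for both $Q=q$ and $Q=rq$.

\smallskip
\textbf{The advantage of $S_1$.} Make $D$ thorough by appending the required queries and ignoring their answers. This does not change its advantage, and it now makes at most $rq$ permutation queries. Proposition~\ref{prop:valid} and Theorem~\ref{thm:monitor}, with $Q=rq$, give
\[
\Adv(D,S_1)\le\theta^2\eta+rq/N.
\]

\smallskip
\textbf{Sampling a bridge.} Suppose that a bridge from $\alpha$ to $\beta$ is needed in a uniform block $b$. By \eqref{eq:uniform}, the segment containing $\beta$ does not span the block. Let $\beta'$ be its first node, at level $i$. Run the forward walk from $\alpha$ to level $i-1$. If the node reached has no outgoing arc, accept, jump to $\beta'$ and continue to $\beta$. Otherwise reject.

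The jump to $\beta'$ has the same probability $1/(N-|T_i|)$ from every accepted node. So an accepted trajectory has exactly the law of the bridge. The acceptance probability is $(N-|T_i|)\,p_b(\alpha,\beta)\ge1/2$.

\smallskip
\textbf{The simulator $S$.} Let $S$ be $S_1$ with bridges sampled in this way. It gives up if $\beta'$ lies on the left boundary, if a bridge is rejected $n$ times, or if a $(q+1)$-st completion is called for. Thus $S$ makes at most $q$ queries to $E$. Apply Theorem~\ref{thm:monitor} to the original distinguisher with $Q=q$. The executions with $S$ and $S_1$ can be coupled so that they differ with probability at most $\theta^2\eta+q2^{-n}$. Therefore
\[
\Adv(D,S)\le2\theta^2\eta+(r+1)q/N\le\eta.
\]

Finally, segments of length at most $1$ are always free and need not be stored. Store the other segments by their end nodes, with their labels, and keep a counter for each block, key and length at least $2$ that has occurred. For one insertion, the keys whose parent or target has positive length can be read off from the two adjacent tables. So each of the $O(rq)$ insertions costs $O(rq)$ operations. Each ripe segment is listed at most once, and the bridges cost $O(rnq)$ operations in total.
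\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:attack}}\label{app:attack}

The attack uses the greedy choice of queries of Rogaway and Steinberger~\cite{RS08}. Let
\[
t=\min\big\{N,\lceil4N^{1-1/(r-1)}\rceil\big\}.
\]
The distinguisher starts with all $N^2$ pairs $(k,x)$ alive. For $i=1,\dots,r$, it knows the input to round $i$ of every live pair. It queries round $i$ at the $t$ most frequent inputs and discards the pairs with other inputs. At least a fraction $t/N$ of the pairs survives each round. So at least $N^2(t/N)^r\ge2rt$ pairs survive to the end, and the distinguisher has computed a ciphertext for each of them. It checks the first $2rt$ of these by cipher queries and outputs $1$ if all are correct. This takes $3rt\le15rN^{1-1/(r-1)}$ queries.

In the real world the output is always $1$. In the ideal world there are at most $N^{rt}$ possible sequences of answers to the permutation queries. Each sequence prescribes the values of $E$ at $2rt$ distinct pairs $(k,x)$. Since $(N)_a\ge(N/e)^a$ for $0\le a\le N$, the ideal cipher takes these values with probability at most $(e/N)^{2rt}$. By a union bound, whatever the simulator does, the output is $1$ with probability at most $(e^2/N)^{rt}\le(e^2/N)^r$. \qed

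\end{document}
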